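\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\hR}{\widehat{\mathbb R}}
\newcommand{\CH}{\mathcal H}
\newcommand{\CK}{\mathcal K}
\newcommand{\CS}{\mathcal S}
\newcommand{\CV}{\mathcal V}
\newcommand{\CD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Dimension drop for Riesz equilibrium measures]
{Dimension drop for Riesz equilibrium measures on self-conformal sets}
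\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study equilibrium measures of the Riesz kernel $|x|^{-s}$ on self-similar sets, attractors of M\"obius iterated function systems and limit sets of convex cocompact Kleinian groups in $\R^n$. Unless the set is locally a piece of a sphere, we prove that these measures have dimension strictly smaller than the dimension $d$ of the set, for every $s\in(0,d)$ outside an explicit finite set. There are no exceptional exponents on the line, in the plane, or in the range $s>n-2$ of stable processes. The proof uses no maximum principle. It rests on a convexity theorem for measures whose Riesz potential preserves polynomials on the support.

\bigskip
\noindent{\footnotesize Key words: \textit{Riesz potential; Equilibrium measure; Fractional Laplacian; Dimension drop; Self-conformal sets.}}
\end{abstract}

\maketitle
\tableofcontents

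\section{Introduction}

For $n\ge1$ and $s>0$, let $I_s$ be the Riesz potential on $\R^n$ defined by
\[
I_s\nu(x):=\int\Phi(x-y)\,d\nu(y),\qquad \Phi(x):=|x|^{-s}.
\]
If $s<n$, it inverts a multiple of the fractional Laplacian $(-\Delta)^{(n-s)/2}$. Let $K\subset\R^n$ be a compact Ahlfors regular set of dimension $d>s$ and let $\Psi\in C^\infty(\R^n)$. We are concerned with the nonzero finite positive measures $\omega$ on $K$ which solve
\begin{equation}\label{eq:frostman}
\left\{\begin{aligned}
I_s\omega&\ge\Psi&&\quad\CH^d\text{-a.e. on }K,\\
I_s\omega&\le\Psi&&\quad\text{on }\supp\omega.
\end{aligned}\right.
\end{equation}
We call them \emph{equilibrium measures}. By Frostman's theorem, the probability measure on $K$ which minimizes $\int I_s\omega\,d\omega$ solves \eqref{eq:frostman} with a constant $\Psi$. It is the limit distribution of minimal energy point configurations. If $\alpha=n-s\in(0,2)$, the hitting distribution on $K$ of the isotropic $\alpha$-stable process started at $z\notin K$ solves \eqref{eq:frostman} with $\Psi=\Phi(\cdot-z)$ near $K$. See \cite{La,BHS} for these facts. The question treated here is whether \emph{dimension drop} occurs, that is, whether
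\[
\dim\omega:=\inf\{\dim_HA:\ \omega(K\setminus A)=0\}<d.
\]

\subsection{Review of the literature}
When $s=n-2$, with the logarithmic kernel in the plane, $\omega$ is a harmonic measure. Dimension drop for planar Cantor sets goes back to Carleson \cite{Ca} and to Makarov and Volberg \cite{MV}. Volberg \cite{Vo93} treated a large class of Cantor repellers, and Batakis \cite{Ba} gave a non-ergodic proof for a class of Cantor sets which also works in space. Urba\'nski and Zdunik \cite{UZ} proved the drop for planar conformal systems which consist of similarities or whose limit set lies in an analytic curve; see also \cite{BZ}. In \cite{Vo22}, Volberg conjectured it for all planar conformal Cantor sets and related it to a free boundary problem for two harmonic functions with analytic ratio.

Without self-similarity, the answer depends on the dimension. Building on Bourgain's method \cite{Bo}, Azzam \cite{Az} proved the drop for Ahlfors regular boundaries with $n-1<d<n$; see also \cite{CT}. Below codimension one, counterexamples were found by David, Jeznach and Julia \cite{DJJ} and by Cai, Jeznach and Tolsa \cite{CJT1,CJT2}.

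Much less is known for the other exponents. If $s=n-1$, then $\Phi$ is the Newtonian kernel of $\R^{n+1}$, and a theorem of Tolsa \cite{To} gives the drop for Ahlfors regular subsets of $\R^n$ with $n-\frac12\le d<n$. Calef \cite{Cal} showed that, on separated self-similar sets, the energy minimizer tends to the normalized Hausdorff measure as $s\uparrow d$. This leaves open whether the two measures are mutually singular for $s<d$. The dimension of the \emph{support} of $\omega$, which is a different quantity, is studied in \cite{Dim}. We know of no dimension drop theorem on such fractals for an exponent which does not come from the Laplacian, even for the middle-thirds Cantor set.

There are several obstacles. Ratios of Green functions and touching point arguments depend on the maximum principle, which fails for $s<n-2$. Complex analysis is not available for Riesz kernels. Moreover, by the counterexamples above, no argument can work under Ahlfors regularity alone.

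\subsection{Framework and main results}
We write $\hR^n=\R^n\cup\{\infty\}$. An \emph{$m$-sphere} is the image of $\hR^m\subset\hR^n$ under a M\"obius map, and $|f'|$ is the conformal factor of a M\"obius map $f$.

\begin{definition}\label{def:sc}{\it
A compact set $K\subset\R^n$ is self-conformal of dimension $d>0$ if there are $c_0>0$ and an open ball $B$ meeting $K$ such that, for all $x\in K$ and $0<r\le\diam K$:

(i) $c_0r^d\le\CH^d(K\cap B(x,r))\le c_0^{-1}r^d$;

(ii) there is a M\"obius map $f$ with $f(\overline B)\subset B(x,r)$, $f(K\cap B)=K\cap f(B)$ and $c_0r\le|f'|\le c_0^{-1}r$ on $B$.

\noindent If the maps in (ii) are similarities, we call $K$ self-similar. We denote by $m$ the least integer such that $K\cap B$ lies in an $m$-sphere.}
\end{definition}

This class contains the attractors of finite systems of contracting similarities or M\"obius maps with the open set condition. Indeed, the open set can be chosen to meet $K$ \cite{Sc,PRSS}, and one takes $B$ inside it. The class also contains the limit sets in $\R^n$ of non-elementary convex cocompact Kleinian groups \cite{Su}. We do not require $K$ to be disconnected.

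We always have $d\le m$. Equality holds only if $K\cap B$ is the intersection of $B$ with an $m$-sphere (see Remark \ref{rem:cap}). That case has to be excluded, since the energy minimizer on a round sphere is uniform.

Our first result concerns self-similar sets.

\begin{theorem}\label{thm:sim}
Assume that $K$ is self-similar, $0<s<d<m$ and $m-s\notin2\N$. Then for every equilibrium measure $\omega$ there is $\eps>0$ such that, for $\omega$-a.e. $x$,
\begin{equation}\label{eq:drop}
\omega(B(x,r))\ge r^{d-\eps}\quad\text{for all sufficiently small }r.
\end{equation}
In particular, $\dim\omega\le d-\eps$ and $\omega$ is singular with respect to $\CH^d|_K$.
\end{theorem}

To prove it, we show by a blow-up that, if \eqref{eq:drop} fails, the potential of the Hausdorff measure is the trace on $K\cap B$ of a real analytic function. Since $I_s$ is nonlocal, this function determines the blow-up of $K$ at any fixed point. Comparing two fixed points then forces $K$ to be flat.

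The next result is the main one.

\begin{theorem}\label{thm:conf}
Assume that $K$ is self-conformal, $0<s<d<m$, and
\begin{equation}\label{eq:nonres}
m-s\notin2\N,\qquad m-2d+s\notin2\N.
\end{equation}
Then every equilibrium measure satisfies \eqref{eq:drop} for some $\eps>0$.
\end{theorem}

Condition \eqref{eq:nonres} excludes finitely many exponents, all of them at most $m-2$. Hence we obtain the following statement.

\begin{corollary}\label{cor}
Let $K$ be self-conformal with $d<m$. Dimension drop holds for all $0<s<d$ if $n\le2$, and for all $n-2<s<d$ if $n\ge3$. In particular, if $0<\alpha<\min\{2,n\}$ and $d>n-\alpha$, then the hitting distribution on $K$ of the isotropic $\alpha$-stable process started outside $K$ has dimension less than $d$.
\end{corollary}

For instance, the whole range $0<s<d$ is covered for the middle-thirds Cantor set, the von Koch curve, the Sierpi\'nski gasket and carpet, and all quasi-Fuchsian limit sets of closed surface groups other than circles.

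For M\"obius maps, different blow-ups have no common open piece, so they cannot be compared as above. Instead, we show that the potential of a blow-up has a rigid property for \emph{every} polynomial density. To state it, fix a continuous function $\vartheta$ on $\R^m$ with $\vartheta(y)=0$ for $|y|\le\frac12$ and $\vartheta(y)=1$ for $|y|\ge1$. For a kernel $\Gamma$ which is smooth off the origin and $J\in\N$, set
\[
\Gamma_{[J]}(x,y):=\Gamma(x-y)-\vartheta(y)\sum_{|\beta|<J}\frac{x^\beta}{\beta!}\,\partial^\beta\Gamma(-y).
\]
Let $\Pi_J$ be the space of polynomials of degree less than $J$. If $\nu$ is a positive measure on $\R^m$ such that
\begin{equation}\label{eq:growth}
\nu(B(x,r))\le Cr^d\quad\text{for all }x\in\R^m,\ r>0,
\end{equation}
with $s<d\le m$, and $P$ is a homogeneous polynomial of degree $j$, then
\begin{equation}\label{eq:W}
W_P(x):=\int\Phi_{[j+m]}(x,y)P(y)\,d\nu(y)
\end{equation}
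is continuous. It is the Riesz potential of $P\nu$, regularized at infinity. We call a closed set $E\subset\R^m$ \emph{nondegenerate} if no nonzero polynomial vanishes on $E$, and every $C^1$ function vanishing on $E$ has zero gradient on $E$.

\begin{theorem}\label{thm:convex}
Assume that $0<s<d\le m$ and $m-s\notin2\N$. Let $\nu$ satisfy \eqref{eq:growth} and have nondegenerate support $E$. Suppose that, for every $j\ge0$ and every homogeneous polynomial $P$ of degree $j$, the function $W_P$ coincides on $E$ with an element of $\Pi_{j+m}$. Then $E$ is convex.
\end{theorem}

The idea is that the hypothesis passes from $\Phi$ to all homogeneous kernels of the right parity, and in particular to their primitives in a given direction. On a segment with endpoints in $E$, the potentials then become orthogonal to polynomials of arbitrarily high degree, and therefore vanish.

Several ingredients come from earlier work. The square root sums in Section \ref{sec:full} are those of Bourgain \cite{Bo}, as used in \cite{Ba,Az}. The comparison of inverse branches and the resulting analytic boundary relation originate in \cite{Vo93,UZ,BZ}. The uniqueness argument by inversion and moments in Section \ref{sec:proof} is due to Riesz \cite{Ri}. Theorem \ref{thm:convex} is in the spirit of the rigidity theorems for symmetric and reflectionless measures \cite{MP,JN}. Its use of segments extends an application of Rolle's theorem on the gaps of a subset of the line in \cite{Vo22}.

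Let us also state what is not proved. We do not treat the exponents excluded by \eqref{eq:nonres}. For them, either $\Phi$ or the densities $|y-\xi|^{s-2d}$ are polyharmonic in $\R^m$; the Newtonian exponent $s=m-2$ is one of these. We do not treat planar holomorphic systems which are not M\"obius, and we give no explicit value of $\eps$.

\medskip
\noindent\textbf{Organization of the paper.} Section \ref{sec:prel} contains an algebraic lemma and the geometry of self-conformal sets. Theorem \ref{thm:convex} is proved in Section \ref{sec:convex}. In Section \ref{sec:full} we derive a free boundary condition from the failure of \eqref{eq:drop}. Theorems \ref{thm:sim} and \ref{thm:conf} are proved in Section \ref{sec:proof}.

\medskip
\noindent\textbf{Notation.} We put $\N=\{1,2,\dots\}$, $\mu=\CH^d|_K$, $F=K\cap B$ and $\mu_F=\CH^d|_F$. The letters $c,C$ stand for positive constants whose value may change, and $X\asymp Y$ means $cY\le X\le CY$. The \emph{pole} of a M\"obius map $f$ is $f^{-1}(\infty)$. We pass to subsequences without relabelling.

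\section{Preliminary}\label{sec:prel}

\subsection{Derivatives of the Riesz kernel}
The arithmetic conditions in our theorems enter through the identity
\begin{equation}\label{eq:lap}
\Delta|y|^{-b}=b(b+2-m)|y|^{-b-2}\quad\text{in }\R^m\setminus\{0\}
\end{equation}
and the following consequence of it.

\begin{lemma}\label{lem:jets}
Assume $b>0$ and $m-b\notin2\N$. Then $q\mapsto|y|^{b+2j}q(\partial)|y|^{-b}$ is a bijection of the space of homogeneous polynomials of degree $j$ on $\R^m$.
\end{lemma}

\begin{proof}[\textbf{Proof}]
The map is linear and preserves this space, so it suffices to prove injectivity. Write $q\ne0$ as $|y|^{2i}q_1$, where $q_1$ has degree $l$ and is not divisible by $|y|^2$. By \eqref{eq:lap}, $\Delta^i|y|^{-b}$ is a nonzero multiple of $|y|^{-b'}$, with $b'=b+2i$. By the chain rule,
\[
|y|^{b'+2l}q_1(\partial)|y|^{-b'}=(-1)^lb'(b'+2)\cdots(b'+2l-2)\,q_1+|y|^2q_2
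\]
for some polynomial $q_2$. The right-hand side is not divisible by $|y|^2$, so it is nonzero.
\end{proof}

\subsection{Geometry of self-conformal sets}\label{sec:geom}
Let $K$ be self-conformal. We will use that a family of M\"obius maps $\psi$ which are uniformly bounded on $B$, with $|\psi'|\asymp1$ on $B$, is relatively compact. Its limits are M\"obius maps with pole outside $\overline B$.

Let $\CS$ be the semigroup generated by those maps in Definition \ref{def:sc}(ii) which send $\overline B$ into $B$. Every $f\in\CS$ satisfies $f(F)=F\cap f(B)$. Moreover, for $x\in F$ and $0<r\le c\dist(x,\partial B)$, there is $f\in\CS$ such that
\begin{equation}\label{eq:copy}
f(\overline B)\subset B(x,r),\qquad|f'|\asymp r\ \text{ on }B.
\end{equation}
Since $f\in\CS$ maps a closed ball into its interior, it is loxodromic. It has an attracting fixed point $x_f\in F$ and a repelling fixed point $\zeta_f\notin\overline B$, and $f^k(x)\to x_f$ for all $x\ne\zeta_f$. By \eqref{eq:copy}, the points $x_f$ are dense in $F$.

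Let $\Sigma$ be an $m$-sphere containing $F$. For $f\in\CS$ we have $F\subset\Sigma\cap f^{-1}(\Sigma)$, so $f(\Sigma)=\Sigma$ by the minimality of $m$. Iterating $f^{-1}$ shows that $\zeta_f\in\Sigma$.

\begin{remark}\label{rem:cap}
If $F\ne\Sigma\cap B$, then by \eqref{eq:copy} every small ball centered on $F$ contains a ball of $\Sigma$ of comparable radius which misses $F$. Hence $F$ has no density point in $\Sigma$. It follows that $\CH^m(F)=0$, and so $d<m$.
\end{remark}

The properties just listed, and the Ahlfors regularity of $F$ inside $B$, are preserved when $(F,B,\CS)$ is transported by a M\"obius map with pole outside $\overline B$. Using a map with pole $\zeta_{f_0}$, for some $f_0\in\CS$, we can arrange that
\[
\Sigma=\hR^m,\qquad\zeta_{f_0}=\infty.
\]
We call this the \emph{standard position}, and we then put $D=B\cap\R^m$.

In standard position, fix $x_0\in F$ and set $F_r=(F-x_0)/r$ and $\mu_r=\CH^d|_{F_r}$. The measures $\mu_r$ satisfy \eqref{eq:growth} uniformly. A vague limit $\nu$ of $\mu_r$ along a sequence $r\to0$ is a \emph{tangent measure} at $x_0$. Let $E$ be its support. By Ahlfors regularity, $F_r\to E$ locally in the Hausdorff sense, $\nu$ satisfies \eqref{eq:growth}, and
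\begin{equation}\label{eq:lower}
\nu(B(x,\rho))\ge c\rho^d\quad\text{for all }x\in E,\ \rho>0.
\end{equation}

\begin{lemma}\label{lem:nondeg}
In standard position, the following statements hold.

(i) No nonzero polynomial on $\R^m$ vanishes on a nonempty relatively open subset of $F$.

(ii) The support of every tangent measure is nondegenerate.

(iii) No nonzero real analytic function on $D$ vanishes on $F$.
\end{lemma}

\begin{proof}[\textbf{Proof}]
(i) Suppose that $q\ne0$ has least degree among the polynomials vanishing on such a subset. Then this subset contains a point $x$ with $\nabla q(x)\ne0$. Take $f_r$ as in \eqref{eq:copy}, and let $\psi$ be a limit of $(f_r-x)/r$ as $r\to0$. Then $\psi$ preserves $\hR^m$, and $\nabla q(x)\cdot\psi=0$ on $F$. Thus $F$ lies in an $(m-1)$-sphere, contrary to the definition of $m$.

(ii) Let $x\in E$ and $\rho>0$. Passing to the limit in \eqref{eq:copy}, we find a M\"obius map $\psi_\rho$ preserving $\hR^m$ such that $\psi_\rho(B)\subset\overline{B(x,\rho)}$, $\psi_\rho(F)\subset E$ and $|\psi_\rho'|\asymp\rho$ on $B$. If a polynomial $q$ vanishes on $E$, then the rational function $q\circ\psi_\rho$ vanishes on $F$, and $q=0$ by (i). If $u\in C^1$ vanishes on $E$ and $\psi$ is a limit of $(\psi_\rho-x)/\rho$ as $\rho\to0$, then $\nabla u(x)\cdot\psi=0$ on $F$. Hence $\nabla u(x)=0$, again by (i).

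(iii) The first nonzero homogeneous term in the Taylor series of such a function at $x_0\in F$ would vanish on the support of a tangent measure at $x_0$. This contradicts (ii).
\end{proof}

\section{Measures whose potential preserves polynomials}\label{sec:convex}

In this section we work in $\R^m$ under the assumptions of Theorem \ref{thm:convex}. For $j\ge0$, let $\CK_j$ be the space of kernels $\Gamma\in C^\infty(\R^m\setminus\{0\})$ such that
\[
\Gamma(\lambda x)=\lambda^j|\lambda|^{-s}\Gamma(x)\quad\text{for all }\lambda\in\R\setminus\{0\}.
\]
For $\Gamma\in\CK_j$ we put
\[
V_\Gamma(x):=\int\Gamma_{[j+m]}(x,y)\,d\nu(y).
\]
The integrand is $O(|y|^{-s-m})$ at infinity, locally uniformly in $x$. Also, \eqref{eq:growth} gives $\int_{B(x,\rho)}|x-y|^{-s}d\nu(y)\le C\rho^{d-s}$. It follows that $V_\Gamma\in C^j(\R^m)$ and that $\partial_lV_\Gamma=V_{\partial_l\Gamma}$ if $j\ge1$. Moreover, $V_\Gamma$ depends continuously, in the locally uniform topology, on the restriction of $\Gamma$ to the unit sphere in the $C^{j+m}$ norm.

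We call $\Gamma\in\CK_j$ \emph{admissible} if $V_\Gamma=p$ on $E$ for some $p\in\Pi_{j+m}$. Since $E$ is nondegenerate, $p$ is unique, and we set
\[
U_\Gamma:=V_\Gamma-p.
\]
The admissible kernels form a closed subspace of $\CK_j$, because $\Pi_{j+m}$ is finite dimensional. If $j\ge1$, then $U_\Gamma$ is a $C^1$ function vanishing on $E$, so its gradient vanishes on $E$. Therefore
\begin{equation}\label{eq:deriv}
\partial_l\Gamma\ \text{ is admissible and }\ U_{\partial_l\Gamma}=\partial_lU_\Gamma.
\end{equation}

\begin{lemma}\label{lem:all}
For every $j\ge0$, all kernels in $\CK_j$ are admissible.
\end{lemma}

\begin{proof}[\textbf{Proof}]
We claim that $Q(x)|x|^{-s-2i}$ is admissible whenever $Q$ is a homogeneous polynomial of degree at least $2i$, and we argue by induction on $i$.

Let $i=0$ and $\deg Q=j$. Write $Q(x-y)=\sum_\gamma x^\gamma P_\gamma(y)$, with $P_\gamma$ homogeneous of degree $j-|\gamma|$. Comparing Taylor polynomials in $x$, we get $V_{Q\Phi}=\sum_\gamma x^\gamma W_{P_\gamma}$. By hypothesis, this coincides on $E$ with an element of $\Pi_{j+m}$.

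Assume the claim for $i$, and let $\deg Q\ge2i+1$. We have
\[
\partial_l\big(Q|x|^{-s-2i}\big)=(\partial_lQ)|x|^{-s-2i}-(s+2i)\,x_lQ\,|x|^{-s-2i-2}.
\]
The left-hand side is admissible by \eqref{eq:deriv}, and so is the first term on the right. Hence $x_lQ|x|^{-s-2i-2}$ is admissible. Every monomial of degree at least $2i+2$ has the form $x_lQ$, so the claim holds for $i+1$.

On the unit sphere, the homogeneous polynomials of degrees $j,j+2,\dots$ span a dense subspace of the smooth functions of parity $(-1)^j$. The lemma follows by closedness.
\end{proof}

For $j\ge0$ we define
\[
Z_j:=\{x\in\R^m:\ U_\Gamma(x)=0\ \text{ for all }\Gamma\in\CK_i\text{ and all }i\ge j\}.
\]
Then $E\subset Z_0\subset Z_1\subset\cdots$. The next lemma is the main step.

\begin{lemma}\label{lem:segment}
If $x,x'\in Z_{j_0}$, then the segment $[x,x']$ is contained in $Z_{2j_0+m}$.
\end{lemma}

\begin{proof}[\textbf{Proof}]
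Let $j\ge2j_0+m$ and $\Gamma\in\CK_j$. Since $j>s$, the kernel $\Gamma$ extends continuously to the origin. Put
\[
e=x'-x\ne0,\qquad z(t)=x+te,\qquad u(t)=U_\Gamma(z(t)).
\]
We write points of $\R^m$ as $y=\tau e+w$ with $w\perp e$, and we set $\partial_e=e\cdot\nabla$. Let $L$ be a Legendre polynomial of $[0,1]$ of degree at least $j+m$, and fix $N>\deg L$.

\medskip\noindent\textbf{Step 1.} \emph{We approximate $\Gamma$ by $N$-th derivatives of kernels in $\CK_{j+N}$.} Define
\[
\widetilde\Gamma(\tau e+w):=\int_0^\tau\frac{(\tau-\sigma)^{N-1}}{(N-1)!}\,\Gamma(\sigma e+w)\,d\sigma .
\]
This function has the homogeneity and the parity of $\CK_{j+N}$. It is smooth where $w\ne0$, and $\widetilde\Gamma(\tau e)$ is a multiple of $\tau^{j+N}|\tau|^{-s}$. Furthermore, $\partial_e^N\widetilde\Gamma=\Gamma$ and
\[
|\partial_e^i\widetilde\Gamma(y)|\le C_i|y|^{j+N-s-i}\quad\text{for all }i\ge0,\ y\ne0.
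\]

In general $\widetilde\Gamma$ is not smooth across the axis $w=0$, so we modify it there. Take $\chi\in C_c^\infty(\R)$ equal to $1$ near $0$. For $0<\eps\le1$ set
\[
\chi_\eps(y)=\chi\Big(\frac{|w|^2}{\eps^2\tau^2}\Big),\qquad
\widetilde\Gamma_\eps(y)=(1-\chi_\eps(y))\widetilde\Gamma(y)+\chi_\eps(y)\widetilde\Gamma(\tau e),
\]
with $\chi_\eps=0$ where $\tau=0$. Then $\widetilde\Gamma_\eps\in\CK_{j+N}$. On the support of $\chi_\eps$ we have $|\tau|\asymp|y|$. Derivatives in the direction $e$ cost no power of $\eps$: we have $|\partial_e^i\chi_\eps|\le C_i|\tau|^{-i}$ uniformly in $\eps$. Consequently $\Gamma_\eps:=\partial_e^N\widetilde\Gamma_\eps\in\CK_j$ satisfies
\begin{equation}\label{eq:unif}
|\partial_e^i\Gamma_\eps(y)|\le C_i|y|^{j-s-i}\quad\text{for all }i\ge0,\ y\ne0,
\end{equation}
uniformly in $\eps$. Finally, $\Gamma_\eps(y)\to\Gamma(y)$ as $\eps\to0$ for every $y\ne0$. Indeed, if $w\ne0$ then $\chi_\eps$ vanishes near $y$ for small $\eps$, while on the axis $\widetilde\Gamma_\eps=\widetilde\Gamma$.

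\medskip\noindent\textbf{Step 2.} \emph{We show that $\int_0^1Lu\,dt=0$.} Let $v(t)=U_{\widetilde\Gamma_\eps}(z(t))$. By Lemma \ref{lem:all} and \eqref{eq:deriv}, for $0\le i\le N$ the derivative $v^{(i)}$ is the restriction to the segment of $U_{\partial_e^i\widetilde\Gamma_\eps}$. This kernel belongs to $\CK_{j+N-i}$, and $j+N-i\ge j_0$. Hence $v^{(i)}(0)=v^{(i)}(1)=0$. Since $L^{(N)}=0$, integration by parts gives $\int_0^1Lv^{(N)}dt=0$.

Now $v^{(N)}(t)=U_{\Gamma_\eps}(z(t))$, and $L$ is orthogonal to all polynomials of degree less than $j+m$. The polynomial corrections in $U_{\Gamma_\eps}$ therefore disappear, and we obtain
\begin{equation}\label{eq:orth}
\int\Big(\int_0^1L(t)\,\Gamma_\eps(z(t)-y)\,dt\Big)d\nu(y)=0.
\end{equation}
By \eqref{eq:unif}, the inner integral is bounded for bounded $y$. For large $|y|$, the orthogonality of $L$, Taylor's formula in $t$ and \eqref{eq:unif} bound it by $C|y|^{-s-m}$. Both bounds are uniform in $\eps$. By dominated convergence, \eqref{eq:orth} holds with $\Gamma$ in place of $\Gamma_\eps$. This says that $\int_0^1Lu\,dt=0$.

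\medskip\noindent\textbf{Step 3.} Since $L$ was an arbitrary Legendre polynomial of degree at least $j+m$, the function $u$ is a polynomial of degree less than $j+m$ on $[0,1]$. By \eqref{eq:deriv}, its derivatives of orders $0,\dots,j-j_0$ vanish at both endpoints. This gives $2(j-j_0+1)\ge j+m$ zeros, counted with multiplicity. Hence $u=0$ on $[0,1]$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:convex}}]
By Carath\'eodory's theorem and $m$ applications of Lemma \ref{lem:segment}, the convex hull of $E$ is contained in $Z_{j_*}$ for some $j_*$. Its interior $O$ is nonempty, since $E$ does not lie in a hyperplane. For $\Gamma\in\CK_j$, Euler's identity and \eqref{eq:deriv} give
\[
(m+j-s)\,U_\Gamma=\sum_{l=1}^m\partial_lU_{x_l\Gamma},\qquad x_l\Gamma\in\CK_{j+1}.
\]
As $m+j-s>0$, a descending induction from $j_*$ shows that $U_\Phi=0$ in $O$.

Suppose that there is $z\in O\setminus E$. Applying $\Delta^m$ at $z$ and using \eqref{eq:lap}, we get
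\[
0=\prod_{i=0}^{m-1}(s+2i)(s+2i+2-m)\cdot\int|z-y|^{-s-2m}\,d\nu(y).
\]
This is impossible, since $m-s\notin2\N$ and $\nu$ is positive. Thus $O\subset E\subset\overline O$, and $E=\overline O$ is convex.
\end{proof}

\section{Equilibrium measures without dimension drop}\label{sec:full}

Let $K$ be self-conformal and $0<s<d$. We denote by $\CV$ the vector space of the functions $h$, real analytic near $\overline B$, such that $I_s(h\mu_F)$ coincides on $F$ with a real analytic function on $B$. Put
\[
a:=2d-s,\qquad h_\xi(y):=|y-\xi|^{-a}\ \ (\xi\in\R^n),\qquad h_\infty:=1.
\]
If $g$ is a M\"obius map with pole $\xi$, then $|g'|^{a/2}$ is a multiple of $h_\xi$. Suppose that $\xi\notin\overline B$. The identity $|g(x)-g(y)|^2=|g'(x)||g'(y)||x-y|^2$ gives
\begin{equation}\label{eq:kelvin}
I_s\big(h\,\CH^d|_{g(F)}\big)(g(x))=|g'(x)|^{-s/2}\,I_s\big(|g'|^{a/2}(h\circ g)\,\mu_F\big)(x).
\end{equation}
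By the chain rule, $|g'|^{a/2}(h_\eta\circ g)$ is a multiple of $h_{g^{-1}(\eta)}$. Hence the property $h_\eta\in\CV$ is preserved when $(F,B,\eta)$ is transported by $g$.

If $f\in\CS$, then $f(F)=F\cap f(B)$, and the potential of a measure carried by $F\setminus f(B)$ is real analytic in $f(B)$. So \eqref{eq:kelvin} also yields, for $\eta\notin\overline B$,
\begin{equation}\label{eq:orbit}
h_\eta\in\CV,\ \ f\in\CS\quad\Longrightarrow\quad h_{f^{-1}(\eta)}\in\CV.
\end{equation}

The result of this section is the following free boundary condition.

\begin{proposition}\label{prop:fb}
Let $\omega$ be an equilibrium measure for which \eqref{eq:drop} fails for every $\eps>0$. Then $h_{\xi_0}\in\CV$ for some $\xi_0\in\hR^n\setminus\overline B$. If $K$ is self-similar, then $\xi_0=\infty$.
\end{proposition}

We use generalized dyadic cubes \cite{KRS}. There are $\rho,c_1\in(0,1)$ and nested finite Borel partitions $\CD_k$, $k\in\N$, of $K$ with the following property. Putting $\ell_k=\rho^k$, each $Q\in\CD_k$ contains a point $x_Q$ such that
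\[
K\cap B(x_Q,c_1\ell_k)\subset Q\subset B(x_Q,C\ell_k).
\]
In particular $\mu(Q)\asymp\ell_k^d$. Let $M=2n+2$, and for $Q\in\CD_k$ define the tail
\[
T(Q):=\int\Big(1+\frac{|y-x_Q|}{\ell_k}\Big)^{-M}d\omega(y).
\]

\begin{lemma}\label{lem:cubes}
Under the assumption of Proposition \ref{prop:fb}, there are $A>0$ and cubes $Q_i\in\CD_{k_i}$, with $k_i\to\infty$, such that $0<T(Q_i)\le A\,\omega(Q_i)$ and
\begin{equation}\label{eq:tv}
\sum_{Q'\in\CD_{k_i+i},\ Q'\subset Q_i}\Big|\frac{\omega(Q')}{\omega(Q_i)}-\frac{\mu(Q')}{\mu(Q_i)}\Big|\to0\quad\text{as }i\to\infty.
\end{equation}
\end{lemma}

\begin{proof}[\textbf{Proof}]
The sums $S_k:=\sum_{Q\in\CD_k}\sqrt{\omega(Q)\mu(Q)}$ are positive, and they are nonincreasing by the Cauchy--Schwarz inequality.

Suppose that $S_k\le C\ell_k^\delta$ for some $\delta>0$. Then the cubes $Q\in\CD_k$ with $\omega(Q)<\ell_k^{-\delta}\mu(Q)$ have total $\omega$-measure at most $\ell_k^{-\delta/2}S_k\le C\ell_k^{\delta/2}$. By the Borel--Cantelli lemma, \eqref{eq:drop} holds with $\eps=\delta/2$, which is excluded. So $S_k$ does not decay exponentially, and for each $i$ there is $k=k_i\ge i$ with
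\begin{equation}\label{eq:slow}
S_{k+i}\ge(1-1/i)S_k.
\end{equation}

For $Q\in\CD_k$ we have
\[
\sqrt{T(Q)}\le C\sum_{Q'\in\CD_k}\Big(1+\frac{|x_Q-x_{Q'}|}{\ell_k}\Big)^{-n-1}\sqrt{\omega(Q')}.
\]
The points $x_Q$ are $c_1\ell_k$-separated, and all cubes in $\CD_k$ have comparable $\mu$-measure. Hence $\sum_Q\sqrt{T(Q)\mu(Q)}\le C_1S_k$. With $A=4C_1^2$, the cubes for which $T(Q)>A\omega(Q)$ contribute at most $S_k/2$ to $S_k$.

If $\omega(Q)>0$, put
\[
b(Q):=\sum_{Q'\in\CD_{k+i},\ Q'\subset Q}\Big(\frac{\omega(Q')}{\omega(Q)}\,\frac{\mu(Q')}{\mu(Q)}\Big)^{1/2}\le1.
\]
Inequality \eqref{eq:slow} reads $\sum_Q\sqrt{\omega(Q)\mu(Q)}\,(1-b(Q))\le S_k/i$. Therefore some $Q_i\in\CD_k$ with $T(Q_i)\le A\omega(Q_i)$ satisfies $1-b(Q_i)\le2/i$. By the Cauchy--Schwarz inequality, the sum in \eqref{eq:tv} is at most $2\sqrt{2(1-b(Q_i))}\le4/\sqrt i$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:fb}}]
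Write $r_i=\ell_{k_i}$ and $z_i=x_{Q_i}$. Let $f_i$ be given by Definition \ref{def:sc}(ii) for the ball $B(z_i,c_1r_i)$. We may assume that $\phi_i:=(f_i-z_i)/r_i$ converges to a M\"obius map $\phi$ with pole $\xi_0\notin\overline B$. If $K$ is self-similar, then $\phi$ is a similarity and $\xi_0=\infty$.

\medskip\noindent\textbf{Step 1.} \emph{The near part of the potential.} Let $\omega_i$ be the image under $f_i^{-1}$ of $\omega|_{f_i(B)}/\omega(Q_i)$. Since $K\cap f_i(B)\subset Q_i$, this is a measure on $F$ of mass at most $1$. The same operation applied to $\mu$ gives $r_i^d\mu(Q_i)^{-1}|\phi_i'|^d\mu_F$. By \eqref{eq:tv}, the two sequences have the same limit when tested against $C_c(B)$. Thus, weakly on $\overline B$,
\[
\omega_i\to\lambda:=b_0|\phi'|^d\mu_F+\lambda',
\]
where $b_0>0$ and $\lambda'$ is carried by $\partial B$. In particular, each $x\in F$ is a limit of points $x_i\in\supp\omega_i$. Put
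\[
u_i(x)=\int\Phi(\phi_i(x)-\phi_i(y))\,d\omega_i(y),\qquad
u(x)=\int\Phi(\phi(x)-\phi(y))\,d\lambda(y).
\]
Since $s<d$, the function $u$ is continuous in $B$. For the same reason, if $\varphi\in C_c(B)$, then $\int\varphi(x)\Phi(\phi_i(x)-\phi_i(y))d\mu(x)$ converges uniformly in $y\in\overline B$ to a continuous function. Together with the lower semicontinuity of the kernel, this gives
\begin{equation}\label{eq:conv}
\int\varphi\,u_i\,d\mu\to\int\varphi\,u\,d\mu,\qquad
\liminf_{i\to\infty}u_i(x_i)\ge u(x)\ \text{ whenever }x_i\to x\in B.
\end{equation}

\medskip\noindent\textbf{Step 2.} \emph{The far part of the potential.} Let $\widetilde\omega_i$ be the image of $\omega/\omega(Q_i)$ under $y\mapsto(y-z_i)/r_i$. For $x\in B$,
\[
\frac{r_i^s}{\omega(Q_i)}(I_s\omega-\Psi)(f_i(x))=u_i(x)+R_i(\phi_i(x)),
\]
where
\[
R_i(z)=\int_{\R^n\setminus\phi_i(B)}\Phi(z-y)\,d\widetilde\omega_i(y)-\frac{r_i^s}{\omega(Q_i)}\Psi(z_i+r_iz).
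\]
Note that $\phi_i(B)\subset B(0,1)$ and $\int(1+|y|)^{-M}d\widetilde\omega_i\le A$.

For $|y|>2$, subtract from $\Phi(z-y)$ its Taylor polynomial in $z$ at $0$ of degree $M-1$. The remainder is holomorphic and $O(|y|^{-s-M})$ in a fixed complex neighborhood of $\overline{B(0,1)}$. For $|y|\le2$ and $y\notin\phi_i(B)$, the kernel itself is holomorphic and bounded in a complex neighborhood of any given compact subset of $\phi(B)$, once $i$ is large. Next, $\omega(Q_i)\ge T(Q_i)/A\ge cr_i^M$. So the term containing $\Psi$ is an element of $\Pi_M$ plus $O(r_i^s)$.

By Montel's theorem, we may therefore write, locally uniformly in $B$,
\[
R_i\circ\phi_i=p_i\circ\phi_i+H+o(1),
\]
with $p_i\in\Pi_M$ and $H$ real analytic in $B$. The function $1/|\phi_i'|$ and the components of $\phi_i/|\phi_i'|$ are polynomials of degree at most $2$. Hence $p_i\circ\phi_i=|\phi_i'|^Mq_i$ with $q_i\in\Pi_{2M+1}$, and \eqref{eq:frostman} becomes
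\begin{equation}\label{eq:rescaled}
u_i+|\phi_i'|^Mq_i+H+o(1)\ \
\begin{cases}\ge0&\mu\text{-a.e. on }F,\\ \le0&\text{on }B\cap\supp\omega_i.\end{cases}
\end{equation}

\medskip\noindent\textbf{Step 3.} \emph{Passage to the limit.} We claim that $t_i:=\sup_F|q_i|$ is bounded. Otherwise we may assume that $t_i\to\infty$ and that $q_i/t_i$ converges uniformly on $F$ to a polynomial $q$ with $\sup_F|q|=1$. Divide \eqref{eq:rescaled} by $t_i$. Integrating the first inequality against $\varphi\mu$, with $0\le\varphi\in C_c(B)$, and using \eqref{eq:conv}, we get $q\ge0$ on $F$. Evaluating the second at points $x_i\to x\in F$, and using $u_i\ge0$, we get $q\le0$ on $F$. This is a contradiction.

So we may assume that $q_i$ converges uniformly on $F$ to a polynomial $q$. By \eqref{eq:conv} and continuity, the first inequality in \eqref{eq:rescaled} gives $u+|\phi'|^Mq+H\ge0$ on $F$. The second gives the reverse inequality. Hence $u$ coincides on $F$ with a real analytic function on $B$. The contribution of $\lambda'$ to $u$ is real analytic in $B$. By \eqref{eq:kelvin}, the rest of $u$ equals $b_0|\phi'|^{-s/2}I_s(|\phi'|^{a/2}\mu_F)$. We conclude that $h_{\xi_0}\in\CV$.
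\end{proof}

\section{Proof of the dimension drop}\label{sec:proof}

Throughout this section, $K$ is self-conformal, $0<s<d<m$ and $m-s\notin2\N$. We suppose that $h_{\xi_0}\in\CV$ for some $\xi_0\notin\overline B$, and we look for a contradiction. Put
\[
\Xi:=\{\xi_0\}\cup\{f^{-1}(\xi_0):\ f\in\CS\}.
\]
By \eqref{eq:orbit}, $h_\xi\in\CV$ for all $\xi\in\Xi$. By \eqref{eq:kelvin}, we may work in standard position.

\subsection{Blow-up of the free boundary condition}

\begin{lemma}\label{lem:blow}
Let $\nu$ be a tangent measure at $x_0\in F$, with support $E$. Let $P$ be a homogeneous polynomial of degree $j$ on $\R^m$. Assume that some $h\in\CV$ satisfies $h(x_0+y)=P(y)+O(|y|^{j+1})$ for $y\in\R^m$ near $0$. Then $W_P$ coincides on $E$ with an element of $\Pi_{j+m}$.
\end{lemma}

\begin{proof}[\textbf{Proof}]
Put $h^r(y)=r^{-j}h(x_0+ry)$. Then $|h^r(y)|\le C|y|^j$ on $F_r$, and $h^r\to P$ locally uniformly in $\R^m$. Since the measures $\mu_r$ satisfy \eqref{eq:growth} uniformly,
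\[
W^r(x):=\int\Phi_{[j+m]}(x,y)h^r(y)\,d\mu_r(y)\to W_P(x)
\]
locally uniformly, along the sequence defining $\nu$.

Modulo $\Pi_{j+m}$, the function $W^r(x)$ equals $r^{s-d-j}I_s(h\mu_F)(x_0+rx)$. On $F$, the potential $I_s(h\mu_F)$ coincides with a real analytic function. Expanding the latter at $x_0$, we find $p_r\in\Pi_{j+m}$ such that
\[
W^r=p_r+O(r^{m+s-d})\quad\text{on bounded subsets of }F_r.
\]
By Lemma \ref{lem:nondeg}(ii), an element of $\Pi_{j+m}$ is determined by its values on a certain finite subset of $E$. Approximating this subset by points of $F_r$, we see that the $p_r$ are bounded in $\Pi_{j+m}$. Any limit $p$ of them satisfies $W_P=p$ on $E$.
\end{proof}

\subsection{The case of one pole}

\begin{proposition}\label{prop:one}
The set $\Xi$ is not a single point.
\end{proposition}

\begin{proof}[\textbf{Proof}]
Suppose that $\Xi=\{\xi_0\}$. Then $\xi_0=\zeta_f$ for all $f\in\CS$, so $\xi_0=\infty$ in standard position. Thus $1\in\CV$, and each $f\in\CS$ acts on $\R^m$ as
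\[
f(x)=x_f+r_fO_f(x-x_f),\qquad0<r_f<1,\quad O_f\in O(m).
\]
Put $E_f=\bigcup_{k\ge0}f^{-k}(F)$ and $\nu_f=\CH^d|_{E_f}$. Since $f(F)=F\cap f(B)$, the set $E_f$ is closed, $f(E_f)=E_f$ and $E_f\cap D=F$. Taking $r=r_f^k$ along a sequence with $O_f^k\to\mathrm{Id}$, we see that $\CH^d|_{E_f-x_f}$ is a tangent measure at $x_f$.

\medskip\noindent\textbf{Step 1.} \emph{We show that $E_f=E_g$ for all $f,g\in\CS$.} Apply Lemma \ref{lem:blow} with $h=P=1$ at $x_f$ and at $x_g$. After subtracting elements of $\Pi_m$, the regularized potentials of $\nu_f$ and $\nu_g$ both vanish on $F$. Their difference is real analytic in $D$, because $\nu_f=\nu_g$ in $D$. By Lemma \ref{lem:nondeg}(iii), it vanishes in $D$. Differentiating at $x_f$, we get
\[
\int\partial^\beta\Phi(x_f-y)\,d(\nu_f-\nu_g)(y)=0\quad\text{for all }|\beta|\ge m.
\]
Let $y^*=(y-x_f)/|y-x_f|^2$. By Lemma \ref{lem:jets} with $b=s$,
\[
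\int q(y^*)|y^*|^s\,d(\nu_f-\nu_g)(y)=0
\]
for every homogeneous polynomial $q$ of degree at least $m$. The image of $|y^*|^{s+2m}(\nu_f-\nu_g)$ under $y\mapsto y^*$ is a finite measure with compact support, and it annihilates all polynomials. So it is zero, and $\nu_f=\nu_g$. We denote the common support by $E$.

\medskip\noindent\textbf{Step 2.} \emph{We show that $E=\R^m$.} Fix $f,g\in\CS$, and consider the homomorphism
\[
\mathbb Z^2\ni(k,l)\mapsto(r_f^kr_g^{-l},O_f^k,O_g^l).
\]
For $k\in\N$ and $l=\lfloor k\log r_f/\log r_g\rfloor$, its values stay in a compact set. Taking differences along a sparse convergent subsequence, we find $k,l\to\infty$ for which the values tend to $(1,\mathrm{Id},\mathrm{Id})$. Along this sequence,
\[
f^kg^{-l}(x)=x_f+r_f^kO_f^k(x_g-x_f)+r_f^kr_g^{-l}O_f^kO_g^{-l}(x-x_g)\to x+x_f-x_g.
\]
The set $E$ is closed and invariant under $f^{\pm1}$ and $g^{\pm1}$. Hence it is invariant under the translations by $\pm(x_f-x_g)$. As the fixed points are dense in $F$, the closed group $\{v:E+v=E\}$ contains $F-F$. By Lemma \ref{lem:nondeg}(i), $F-F$ contains bases of $\R^m$ made of arbitrarily short vectors. So this group is $\R^m$, and $E=\R^m$. Then $F=D$, which contradicts $d<m$.
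\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:sim}}]
Suppose that \eqref{eq:drop} fails for every $\eps>0$. Proposition \ref{prop:fb} gives $h_\infty\in\CV$. All elements of $\CS$ fix $\infty$, so $\Xi$ is a single point. This contradicts Proposition \ref{prop:one}. The last assertion of the theorem follows from \eqref{eq:drop} by the Vitali covering lemma.
\end{proof}

\subsection{The case of several poles}

\begin{lemma}\label{lem:poles}
Assume that $\Xi$ has at least two points and that $m-a\notin2\N$. Let $x_0\in F$ and $j\ge0$. Then every polynomial of degree at most $j$ on $\R^m$ is the Taylor polynomial of degree $j$ at $x_0$ of $h|_{\R^m}$ for some $h\in\CV$.
\end{lemma}

\begin{proof}[\textbf{Proof}]
Identify $\hR^n$ with the unit sphere of $\R^{n+1}$, and let $Z$ be the smallest real algebraic subset containing $\Xi$. M\"obius maps send algebraic subsets to algebraic subsets. For $f\in\CS$ we have $f^{-1}(\Xi)\subset\Xi$, and so $f^{-1}(Z)\subset Z$. The decreasing sequence $f^{-k}(Z)$ is eventually constant by Hilbert's basis theorem. Hence $f(Z)=Z$. Since $Z$ is closed and contains a point other than $\zeta_f$, it contains $x_f$. Thus $F\subset Z$, and Lemma \ref{lem:nondeg}(i) gives $\R^m\subset Z$.

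We may take $x_0=0$. If the conclusion fails, there is a nonzero operator $\Lambda=\sum_{|\beta|\le j}c_\beta\partial^\beta$ in the variables of $\R^m$ such that $\Lambda h_\xi(0)=0$ for all $\xi\in\Xi$. The function
\[
q(\xi):=|\xi|^{a+2j}\Lambda h_\xi(0)
\]
is a polynomial on $\R^n$. The set $\{q=0\}\cup\{\infty\}$ is algebraic and contains $\Xi$, so it contains $\R^m$. Therefore $\Lambda|y|^{-a}=0$ in $\R^m\setminus\{0\}$. By scaling, the same holds for each homogeneous part of $\Lambda$. This contradicts Lemma \ref{lem:jets} with $b=a$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:conf}}]
Suppose that \eqref{eq:drop} fails for every $\eps>0$. By Proposition \ref{prop:fb}, we are in the setting of this section. By Proposition \ref{prop:one}, $\Xi$ has at least two points. The second condition in \eqref{eq:nonres} says that $m-a\notin2\N$, so Lemma \ref{lem:poles} applies.

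Let $\nu$ be a tangent measure at some point of $F$. Its support $E$ is nondegenerate by Lemma \ref{lem:nondeg}(ii). By Lemmas \ref{lem:poles} and \ref{lem:blow}, for every homogeneous polynomial $P$ of degree $j$, the potential $W_P$ coincides on $E$ with an element of $\Pi_{j+m}$. Theorem \ref{thm:convex} shows that $E$ is convex. Being nondegenerate, $E$ then contains a ball of $\R^m$.

This ball contains at least $c\rho^{-m}$ disjoint balls of radius $\rho$, for all small $\rho$. By \eqref{eq:lower}, its $\nu$-measure is at least $c\rho^{d-m}$. Since $d<m$, letting $\rho\to0$ contradicts \eqref{eq:growth}.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor}}]
In both cases $s>n-2\ge m-2$. Hence $m-2d+s<m-s<2$, and \eqref{eq:nonres} holds. The last statement is the case $s=n-\alpha$, with $\Psi=\Phi(\cdot-z)$ near $K$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Az} J. Azzam, \emph{Dimension drop for harmonic measure on Ahlfors regular boundaries}, Potential Anal. 53 (2020), 1025--1041.

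\bibitem{Ba} A. Batakis, \emph{Harmonic measure of some Cantor type sets}, Ann. Acad. Sci. Fenn. Math. 21 (1996), 255--270.

\bibitem{BZ} A. Batakis and A. Zdunik, \emph{Hausdorff and harmonic measures on non-homogeneous Cantor sets}, Ann. Acad. Sci. Fenn. Math. 40 (2015), 279--303.

\bibitem{BHS} S. Borodachov, D. Hardin and E. Saff, \emph{Discrete Energy on Rectifiable Sets}, Springer, 2019.

\bibitem{Bo} J. Bourgain, \emph{On the Hausdorff dimension of harmonic measure in higher dimension}, Invent. Math. 87 (1987), 477--483.

\bibitem{CJT1} Y. Cai, C. Jeznach and X. Tolsa, \emph{A circular Cantor construction without dimension drop for harmonic measure}, arXiv:2610.15759.

\bibitem{CJT2} Y. Cai, C. Jeznach and X. Tolsa, \emph{Failure of dimension drop for harmonic measure on Ahlfors regular flat boundaries}, arXiv:2610.15805.

\bibitem{CT} Y. Cai and X. Tolsa, \emph{Dimension drop for harmonic measure on Ahlfors regular boundaries}, arXiv:2604.21047.

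\bibitem{Cal} M. Calef, \emph{Riesz $s$-equilibrium measures on $d$-dimensional fractal sets as $s$ approaches $d$}, J. Math. Anal. Appl. 371 (2010), 564--572.

\bibitem{Ca} L. Carleson, \emph{On the support of harmonic measure for sets of Cantor type}, Ann. Acad. Sci. Fenn. Ser. A I Math. 10 (1985), 113--123.

\bibitem{DJJ} G. David, C. Jeznach and A. Julia, \emph{Cantor sets with absolutely continuous harmonic measure}, Adv. Math. 435 (2023).

\bibitem{Dim} \emph{Dimensionality of equilibrium measures for Riesz energies}, preprint, arXiv:2612.49974.

\bibitem{JN} B. Jaye and F. Nazarov, \emph{Reflectionless measures for Calder\'on--Zygmund operators I: general theory}, J. Anal. Math. 135 (2018), 599--638.

\bibitem{KRS} A. K\"aenm\"aki, T. Rajala and V. Suomala, \emph{Existence of doubling measures via generalised nested cubes}, Proc. Amer. Math. Soc. 140 (2012), 3275--3281.

\bibitem{La} N. S. Landkof, \emph{Foundations of Modern Potential Theory}, Springer, 1972.

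\bibitem{MV} N. Makarov and A. Volberg, \emph{On the harmonic measure of discontinuous fractals}, LOMI preprint E-6-86, 1986.

\bibitem{MP} P. Mattila and D. Preiss, \emph{Rectifiable measures in $\R^n$ and existence of principal values for singular integrals}, J. London Math. Soc. 52 (1995), 482--496.

\bibitem{PRSS} Y. Peres, M. Rams, K. Simon and B. Solomyak, \emph{Equivalence of positive Hausdorff measure and the open set condition for self-conformal sets}, Proc. Amer. Math. Soc. 129 (2001), 2689--2699.

\bibitem{Ri} M. Riesz, \emph{Int\'egrales de Riemann--Liouville et potentiels}, Acta Sci. Math. (Szeged) 9 (1938), 1--42.

\bibitem{Sc} A. Schief, \emph{Separation properties for self-similar sets}, Proc. Amer. Math. Soc. 122 (1994), 111--115.

\bibitem{Su} D. Sullivan, \emph{The density at infinity of a discrete group of hyperbolic motions}, Publ. Math. IH\'ES 50 (1979), 171--202.

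\bibitem{To} X. Tolsa, \emph{The dimension of harmonic measure on some AD-regular flat sets of fractional dimension}, arXiv:2301.04084.

\bibitem{UZ} M. Urba\'nski and A. Zdunik, \emph{Hausdorff dimension of harmonic measure for self-conformal sets}, Adv. Math. 171 (2002), 1--58.

\bibitem{Vo93} A. Volberg, \emph{On the dimension of harmonic measure of Cantor repellers}, Michigan Math. J. 40 (1993), 239--258.

\bibitem{Vo22} A. Volberg, \emph{One phase problem for two positive harmonic function: below the codimension $1$ threshold}, arXiv:2205.03687.

\end{thebibliography}

\end{document}
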